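\documentclass[a4paper,12pt,oneside]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{geometry}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{rem}[theorem]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\uh}{\mathfrak{H}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\Lc}{\mathcal{L}}
\newcommand{\Qc}{\mathcal{Q}}
\newcommand{\SL}{\operatorname{SL}}
\newcommand{\Cl}{\operatorname{Cl}}
\newcommand{\sym}{\operatorname{sym}}
\newcommand{\abs}[1]{\lvert{#1}\rvert}
\newcommand{\half}{\tfrac12}

\title{Non-vanishing for half-integral weight $L$-functions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

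\begin{abstract}
In every large weight $k+\frac12$, a positive proportion of the Hecke eigenforms in Kohnen's plus space are shown to have a non-zero central $L$-value, indeed one of size $\sqrt{\log k}$. These $L$-functions have no Euler product, and the usual mollifier is replaced by a sharp fourth moment inequality derived from closed geodesics. The result extends to twists and to other points of the critical line.
\end{abstract}

\maketitle

\section{Introduction}

How often the members of a family of $L$-functions vanish at the central point is one of the standing questions of analytic number theory. Comparing the first two moments usually gives non-vanishing for a proportion which decays like a power of a logarithm, as in the work of Duke \cite{duke}. To reach a positive proportion one inserts a mollifier, that is, a short approximation to the reciprocal of the Euler product. For modular forms of integral weight this was carried out by Iwaniec--Sarnak \cite{iwaniec-sarnak} and, in a single large weight, by Luo \cite{luo} and Balkanova--Frolenkov \cite{balkanova-frolenkov}.

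This paper is concerned with a family in which no such mollifier is available. Let $\B_k$ be an orthogonal basis of Hecke eigenforms for Kohnen's plus space of weight $k+\frac12$ on $\Gamma_0(4)$. We scale the Fourier coefficients $a_f(n)$ of $f\in\B_k$ to have mean square of order one (see \S\ref{sec:forms}) and put
\[
L(s,f)=\sum_{n\geq1}a_f(n)n^{-s}.
\]
This series is entire and has a functional equation with centre $s=\frac12$. Its additive twists obey the Vorono\"i formulae of Duke--Iwaniec \cite{duke-iwaniec} and, in general form, of Assing--Corbett \cite{assing-corbett}. As the latter authors stress, it is not an Euler product. One would like to know how much of the analytic theory of $L$-functions survives this loss.

Several parts are known to survive. In the twist aspect K{\i}ral \cite{kiral} proved a subconvex bound and Dunn--Zaharescu \cite{dunn-zaharescu} evaluated the second moment. In the weight aspect, Ramakrishnan--Shankhadhar \cite{ramakrishnan-shankhadhar} and Kohnen--Raji \cite{kohnen-raji} showed that some eigenform of large weight has a non-zero $L$-value at a given point of the critical strip off the central line. The closest work to ours is that of Creech--Twiss--Wei--Zenz \cite{ctwz}. They evaluate the second moment of $L(\frac12,f)$ in a single weight, break convexity, and deduce a quantitative simultaneous non-vanishing result. As far as we are aware, non-vanishing for a positive proportion has remained open.

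Here we prove it. The simplest case of Theorem \ref{thm:L} states that there is an absolute constant $c>0$ such that, for every sufficiently large integer $k$,
\begin{equation}\label{eq:preview}
\#\Big\{f\in\B_k\,:\,\abs{L(\half,f)}\geq c\sqrt{\log k}\Big\}\ \geq\ c\,\#\B_k .
\end{equation}
There is no average over $k$ and no unproved hypothesis. The same holds at each point $\frac12+it$ with $\abs t\leq\sqrt k$, and after twisting by any fixed multiplicative or additive character of odd modulus. The size in \eqref{eq:preview} is the true one, and we obtain the order of magnitude of all the low moments (Corollary \ref{cor:moments}):
\[
\frac1{\#\B_k}\sum_{f\in\B_k}\abs{L(\half,f)}^{r}\asymp(\log k)^{r/2}\qquad(0<r\leq2).
\]

\subsection{From mollifiers to fourth moments}

We correlate $L(\frac12,f)$ with a short piece of its own series, an idea of Rudnick--Soundararajan \cite{rudnick-sound}. Our piece is
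\[
M(f)=\sum_{d}a_f(\abs d)\abs d^{-1/2},
\]
where $d$ runs over the odd fundamental discriminants with $0<(-1)^kd\leq k^{1/20}$. The averages of $L(\frac12,f)M(f)$ and of $L(\frac12,f)^2$ both have order $\log k$. H\"older's inequality therefore gives \eqref{eq:preview} as soon as $M(f)^4$ is of order $(\log k)^2$ on average, as it would be for a Gaussian variable. The argument has no room to spare: any unbounded loss in the fourth moment destroys the positive proportion.

\subsection{Closed geodesics as a source of the fourth moment}

The Petersson formula averages products of two coefficients, and there is no multiplicativity with which to reduce four coefficients to two. We use instead a formula of Kohnen \cite{kohnen85}. It writes $a_f(\abs d)a_f(\abs{d'})$ as a period of the Shimura lift of $f$ over the closed geodesics of discriminant $dd'$, weighted by a genus character. A fourth moment in half-integral weight thus becomes a second moment of periods in integral weight. It is classical that such second moments are governed by the relative position of geodesics; see Katok \cite{katok}.

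In large weight, distinct geodesics give nearly orthogonal functionals (\S\ref{sec:cycles}). Orthogonality of genus characters then retains only the quadruples of discriminants which are equal in pairs. This gives the Gaussian bound, Proposition \ref{prop:fourth}. From it we deduce Theorem \ref{thm:linear}, which applies to general linear forms in the $a_f(n)$. The passage to $L$-values, through Vorono\"i summation, is made in \S\ref{sec:L}.

\subsection{Comparison with integral weight}

The analogue of \eqref{eq:preview} is false in integral weight. There the central values are non-negative with bounded mean, so those of size $\sqrt{\log k}$ have density zero. The Hecke relations also inflate the fourth moment of a partial sum to $(\log k)^6$. So our argument depends on the failure of multiplicativity.

We should say what is not achieved. One expects $L(\frac12,f)\neq0$ for almost all $f$. The proportion obtained here is small, and we do not compute it. Nor do we bound the fourth moment of the complete $L$-value.

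\section{Notation and Half-Integral Weight Constructions}\label{sec:not}

Throughout, $k$ is a sufficiently large integer and $\kappa=k+\frac12$. We write $e(z)=e^{2\pi iz}$, and $d\mu=y^{-2}dx\,dy$ on the upper half-plane $\uh$. Implied constants are absolute unless stated otherwise. For a discriminant $D$ let $\chi_D=\big(\frac D\cdot\big)$ be the Kronecker symbol. We put $X=k^{1/20}$ and
\[
\D=\{d\text{ square-free}\,:\,d\equiv1\ (\mathrm{mod}\ 4),\ 0<(-1)^kd\leq X\}.
\]

Our cut-off functions are
\[
V_s(x)=\frac1{\Gamma(s)}\int_x^\infty e^{-u}u^{s-1}\,du .
\]
Let $s=\sigma+it$ with $k/3\leq\sigma\leq3k$ and $\abs t\leq\sqrt k$. Then
$\Gamma(\sigma)^2/\abs{\Gamma(s)}^2=\prod_{j\geq0}(1+t^2/(\sigma+j)^2)\ll1$.
The integral is at most $\min(\Gamma(\sigma),x^{-2}\Gamma(\sigma+2))$ in modulus, and the complementary integral over $[0,x]$ is at most $x^\sigma/\sigma\leq(ex/\sigma)^\sigma\Gamma(\sigma)$. Hence
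\begin{equation}\label{eq:V}
V_s(x)\ll(1+x/k)^{-2}\quad(x>0),\qquad V_s(x)=1+O(2^{-\sigma})\quad(0<x\leq\sigma/6).
\end{equation}

\subsection{Cusp forms and the plus space}\label{sec:forms}

For a holomorphic cusp form $h$ of weight $\ell$ on $\Gamma=\SL_2(\Z)$ or $\Gamma_0(4)$ write
\[
h(z)=\sum_{n\geq1}a_h(n)n^{\frac{\ell-1}2}e(nz),\qquad\|h\|^2=\int_{\Gamma\backslash\uh}\abs{h}^2y^\ell\,d\mu .
\]
We call $h$ \emph{normalised} if $\|h\|^2=\Gamma(\ell)(4\pi)^{1-\ell}$.

The plus space consists of the cusp forms of weight $\kappa$ on $\Gamma_0(4)$, for the $\vartheta$-multiplier, whose $n$-th coefficient vanishes unless $(-1)^kn\equiv0,1\pmod4$. By \cite{kohnen80} it is isomorphic as a Hecke module to $S_{2k}(\SL_2(\Z))$. It therefore has an orthogonal basis $\B_k$ of normalised Hecke eigenforms with real coefficients, unique up to signs, and $\#\B_k=k/6+O(1)$.

We need two further facts about this space. Let $f_0$ be the part of the Fourier series of $f\in\B_k$ with $4\mid n$. Kohnen's description of the plus space as an eigenspace of $U_4W_4$ \cite[Proposition 2]{kohnen80} amounts to
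\begin{equation}\label{eq:fricke}
f\Big(\frac{-1}{16z}\Big)=\epsilon_k\sqrt2\,(-4iz)^\kappa f_0(z),\qquad\epsilon_k=\Big(\frac2{2k+1}\Big).
\end{equation}
Next let $(-1)^km\equiv0,1\pmod4$. The Petersson formula for the plus space \cite[Proposition 4]{kohnen85}, with the Kloosterman sums bounded trivially, gives
\[
\sum_{f\in\B_k}a_f(m)a_f(n)=\frac{2k-1}3\,\delta_{m=n}+O\Big(k\sum_{c\geq1}\Big|J_{k-\frac12}\Big(\frac{\pi\sqrt{mn}}c\Big)\Big|\Big).
\]
Since $\abs{J_\nu(x)}\leq(ex/2\nu)^\nu$, it follows that
\begin{equation}\label{eq:petersson}
\sum_{f\in\B_k}a_f(m)a_f(n)=\frac{2k-1}3\,\delta_{m=n}+O(k2^{-k})\qquad(mn\leq k^2/100).
\end{equation}

\subsection{Quadratic forms and closed geodesics}

Let $Q=[a,b,c]$ be an integral binary quadratic form of non-square discriminant $D=D_Q>0$. Its roots are the end points of a geodesic $S_Q\subset\uh$, which we orient from $(-b-\sqrt D)/2a$ to $(-b+\sqrt D)/2a$. Let $\Gamma_Q$ be the stabiliser of $Q$ in $\SL_2(\Z)$. For $F\in S_{2k}(\SL_2(\Z))$ define
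\[
P_Q(F)=D^{\frac{1-k}2}\int_{\Gamma_Q\backslash S_Q}F(z)Q(z,1)^{k-1}\,dz .
\]
On $S_Q$ one has $\abs{Q(z,1)}=y\sqrt D$. With $ds$ denoting hyperbolic arc length, this gives
\begin{equation}\label{eq:period-trivial}
\abs{P_Q(F)}\leq\int_{\Gamma_Q\backslash S_Q}y^k\abs{F(z)}\,ds .
\end{equation}

The $\SL_2(\Z)$-classes of primitive forms of discriminant $D$ make up a group $\Cl(D)$ of order $h(D)$. For these forms the length of $\Gamma_Q\backslash S_Q$ is a number $l(D)$ depending only on $D$, and Dirichlet's class number formula reads
\begin{equation}\label{eq:class-number}
h(D)\,l(D)=2\sqrt D\,L(1,\chi_D).
\end{equation}

Suppose that $D=dd'$ with distinct $d,d'\in\D$. The genus character is defined by $\omega_d(Q)=0$ if $\gcd(a,b,c,d)>1$, and otherwise by $\omega_d(Q)=\chi_d(m)$ for any value $m$ of $Q$ coprime to $d$. It restricts to a character of $\Cl(D)$. It vanishes on imprimitive forms, because $p^2\mid dd'$ forces $p\mid d$.

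\subsection{The Shimura lift and period formulae}

For $f\in\B_k$ let $F_f\in S_{2k}(\SL_2(\Z))$ be the corresponding eigenform with first coefficient $1$, and put $\lambda_f(n)=a_{F_f}(n)$. By the Rankin--Selberg formula,
\[
\|F_f\|^2=w_f\,\Gamma(2k)(4\pi)^{1-2k},\qquad w_f=\frac{L(1,\sym^2F_f)}{2\pi^2}.
\]
Thus the forms $w_f^{-1/2}F_f$ are normalised and orthogonal. Lau and Wu \cite{lau-wu} show that the harmonic average of any fixed complex power of $L(1,\sym^2F_f)$ converges as $k\to\infty$. For the exponent $-1$ this gives
\begin{equation}\label{eq:lau-wu}
\sum_{f\in\B_k}w_f^{-2}\ll k .
\end{equation}

Write $c_f(n)=a_f(n)n^{(\kappa-1)/2}$, and let $d,d'\in\D$ be distinct. The formulae of Kohnen--Zagier \cite[Theorem 1]{kohnen-zagier} and Kohnen \cite[Theorem 3]{kohnen85} are
\begin{align*}
\frac{6\,c_f(\abs d)^2}{\|f\|^2}&=\frac{\Gamma(k)}{\pi^k}\abs d^{k-\frac12}\frac{L(\half,F_f\times\chi_d)}{\|F_f\|^2},\\
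\frac{6\,c_f(\abs d)c_f(\abs{d'})}{\|f\|^2}&=\pm\frac{2^k(dd')^{\frac{k-1}2}}{\|F_f\|^2}\sum_{Q\in\Cl(dd')}\omega_d(Q)P_Q(F_f).
\end{align*}
The sign depends only on $k$. The factor $6$ is the index of $\Gamma_0(4)$, by which those authors divide their inner product. The duplication formula for $\Gamma$ turns these identities into
\begin{align}
w_f\,a_f(\abs d)^2&=\tfrac16L(\half,F_f\times\chi_d),\label{eq:KZ}\\
w_f^{1/2}a_f(\abs d)a_f(\abs{d'})&=\frac{\gamma_k}{(dd')^{1/4}}\sum_{Q\in\Cl(dd')}\omega_d(Q)\frac{P_Q(F_f)}{\|F_f\|},\label{eq:kohnen}
\end{align}
where
\[
\gamma_k^2=\frac{\sqrt\pi\,\Gamma(k+\half)}{18\,\Gamma(k)}\asymp\sqrt k .
\]

\section{Mean Values, Cycle Integrals and Class Numbers}\label{sec:back}

We prepare three estimates. In each it matters that no logarithm is lost.

\subsection{A large sieve in a single weight}

The following is a standard argument; compare \cite[Theorem 3.2]{iwaniec}.

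\begin{lemma}\label{lem:sieve}
Let $\B$ be either $\B_k$ or $\{w_f^{-1/2}F_f:f\in\B_k\}$. For $R\geq1$ and $\alpha_n\in\C$ we have
\[
\sum_{h\in\B}\Big|\sum_{n\leq R}\alpha_na_h(n)\Big|^2\ll(k+R)\sum_{n\leq R}\abs{\alpha_n}^2 .
\]
\end{lemma}

\begin{proof}
Let $\ell\in\{\kappa,2k\}$ be the weight. By duality it is enough to prove that $\sum_{n\leq R}\abs{a_h(n)}^2\ll k+R$ for every normalised $h$ in the span of $\B$. The region $0\leq x<1$, $y>Y$ contains $O(1+1/Y)$ points of any $\SL_2(\Z)$-orbit \cite[Lemma 2.10]{iwaniec}. Integrating $\abs h^2y^\ell$ over it, we get
\[
\Gamma(\ell-1)\sum_{n\geq1}\abs{a_h(n)}^2\,V_{\ell-1}(4\pi nY)\ll(1+1/Y)\,\Gamma(\ell).
\]
Take $Y=\ell/(100R)$. By \eqref{eq:V} the cut-off is at least $\frac12$ for $n\leq R$, and the claim follows.
\end{proof}

\subsection{Near-orthogonality of cycle integrals}\label{sec:cycles}

Put $\Delta=X^2=k^{1/10}$. Let $\Qc$ be the set of primitive forms of non-square discriminant in $(0,\Delta]$, and let $[\Qc]$ be its set of $\SL_2(\Z)$-classes.

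\begin{lemma}\label{lem:cycles}
For any function $\xi\colon[\Qc]\to\C$ we have
\[
\sum_{f\in\B_k}\Big|\sum_{Q\in[\Qc]}\xi(Q)\frac{P_Q(F_f)}{\|F_f\|}\Big|^2\ll\sqrt k\,\Big(\sum_{Q\in[\Qc]}\abs{\xi(Q)}^2\,l(D_Q)+\max\abs\xi^2\Big).
\]
\end{lemma}

\begin{proof}
The left-hand side is the maximum of $\abs{\sum\xi(Q)P_Q(F)}^2$ over $F\in S_{2k}(\SL_2(\Z))$ with $\|F\|=1$. Fix such an $F$. Put $\Phi=y^k\abs F$, which is $\SL_2(\Z)$-invariant, and $r=k^{-1/2}$.

In the disc model centred at $z$, the function $\Phi$ is $(1-\abs\zeta^2)^k$ times the modulus of a holomorphic function of $\zeta$. The first factor is $\asymp1$ on the hyperbolic ball $B(z,r)$. The mean value inequality therefore gives
\[
\Phi(z)\ll k\int_{B(z,r)}\Phi\,d\mu .
\]
Let $T_Q$ be the $r$-neighbourhood of $S_Q$. A ball of radius $r$ meets $S_Q$ in length at most $2r$, so \eqref{eq:period-trivial} yields
\[
P_Q(F)\ll\sqrt k\int_{\Gamma_Q\backslash T_Q}\Phi\,d\mu .
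\]
Sum over $[\Qc]$, fold onto the standard fundamental domain $\mathcal F$, and apply the Cauchy--Schwarz inequality. The result is
\begin{equation}\label{eq:tubes}
\Big|\sum_{Q\in[\Qc]}\xi(Q)P_Q(F)\Big|^2\ll k\sum_{Q,Q'\in\Qc}\abs{\xi(Q)\xi(Q')}\,\mu(\mathcal F\cap T_Q\cap T_{Q'}).
\end{equation}

First consider the terms with $Q'=\pm Q$. Since $T_{-Q}=T_Q$, they contribute at most
\[
2k\sum_{Q\in\Qc}\abs{\xi(Q)}^2\mu(\mathcal F\cap T_Q)=4k\sinh(r)\sum_{Q\in[\Qc]}\abs{\xi(Q)}^2\,l(D_Q),
\]
which is acceptable.

Next let $Q=[a,b,c]$ and $Q'=[a',b',c']$ satisfy $Q'\neq\pm Q$ and $T_Q\cap T_{Q'}\neq\emptyset$. These forms are irreducible over $\Q$ and not proportional, so their resultant is a non-zero integer. Four times the resultant is $n^2-D_QD_{Q'}$, where $n=bb'-2ac'-2a'c$. Hence
\[
\Big|\frac{n^2}{D_QD_{Q'}}-1\Big|\geq\Delta^{-2}.
\]
The left-hand side equals $\sin^2\theta$ if the two geodesics cross at an angle $\theta$, and $\sinh^2\rho$ if they are disjoint and at distance $\rho$. The second case cannot occur, since $\rho\leq2r$. So they cross, with $\sin\theta\geq1/\Delta$. The projection to $S_Q$ of a point of $T_Q\cap T_{Q'}$ lies within $2r$ of $S_{Q'}$. By the sine rule it lies within $O(r\Delta)$ of the crossing. Thus $\mu(T_Q\cap T_{Q'})\ll r^2\Delta$.

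Finally, suppose that $T_Q$ meets $\mathcal F$. Then $S_Q$ contains a point with $y\geq\frac12$ and $\abs x\leq1+y$. As $S_Q$ has centre $-b/2a$ and radius $\sqrt{D_Q}/2\abs a$, this forces $\abs a\leq\sqrt\Delta$ and $\abs b\leq4\sqrt\Delta$. The form $Q$ is determined by $a$, $b$ and $D_Q$, so there are $O(\Delta^2)$ possibilities. The terms of \eqref{eq:tubes} with $Q'\neq\pm Q$ therefore contribute
\[
\ll k\cdot\Delta^4\cdot r^2\Delta\cdot\max\abs\xi^2=\sqrt k\,\max\abs\xi^2 .\qedhere
\]
\end{proof}

\subsection{Class numbers on average}

\begin{lemma}\label{lem:class}
We have
\[
\sum_{\substack{d,d'\in\D\\d\neq d'}}\frac{L(1,\chi_{dd'})}{dd'}\ll(\log k)^2 .
\]
\end{lemma}

\begin{proof}
By symmetry assume $\abs{d'}<\abs d$. It suffices to show that, for fixed $d'$ and $Y\geq\max(1,\abs{d'}/2)$, the sum of $L(1,\chi_{dd'})$ over $Y<\abs d\leq2Y$ is $O(Y)$. By positivity we may sum over all $d\equiv1\pmod4$ in this range for which $dd'$ is positive and not a square. The modulus $dd'$ is at most $4Y^2$, so the P\'olya--Vinogradov inequality gives
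\[
L(1,\chi_{dd'})=\sum_{n\leq Y^{3/2}}\frac{\chi_d(n)\chi_{d'}(n)}n+O(1).
\]
In the finite sum we may restore the $O(\sqrt Y)$ values of $d$ for which $dd'$ is a square, at a cost $O(\sqrt Y\log2Y)$. Now sum over $d$ first. The squares $n$ contribute $O(Y)$ in total. For any other $n$ the sum of $\chi_d(n)$ is $O(\sqrt n\log2n)$, again by P\'olya--Vinogradov, and these $n$ contribute $O(Y^{3/4}\log2Y)$.
\end{proof}

\section{The main theorem for linear forms}\label{sec:main}

The fundamental inequality is the following.

\begin{prop}\label{prop:fourth}
Let $\alpha_d\in\C$ satisfy $\abs{\alpha_d}\leq\abs d^{-1/2}$ for $d\in\D$. Then
\[
\sum_{f\in\B_k}w_f\Big|\sum_{d\in\D}\alpha_d\,a_f(\abs d)\Big|^4\ll k(\log k)^2 .
\]
\end{prop}

\begin{proof}
The squared modulus of the inner sum is at most $A(f)+\abs{E(f)}$, where
\[
A(f)=\sum_{d\in\D}\frac{a_f(\abs d)^2}{\abs d},\qquad E(f)=\sum_{d\neq d'}\alpha_d\overline{\alpha_{d'}}\,a_f(\abs d)a_f(\abs{d'}).
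\]
We bound the weighted mean squares of these two terms in turn.

\smallskip
\textit{Step 1: distinct discriminants.} By \eqref{eq:kohnen},
\[
w_f^{1/2}E(f)=\gamma_k\sum_{Q\in[\Qc]}\xi(Q)\frac{P_Q(F_f)}{\|F_f\|},\qquad\xi(Q)=D_Q^{-1/4}\sum_{\substack{d,d'\in\D\\dd'=D_Q}}\alpha_d\overline{\alpha_{d'}}\,\omega_d(Q).
\]
The divisor bound gives $\xi(Q)\ll1$.

Suppose that $D=dd'=d_1d_1'$ and that $\omega_d=\omega_{d_1}$ on $\Cl(D)$. Every prime $p$ with $\chi_D(p)=1$ is represented by a primitive form of discriminant $D$, and so satisfies $\chi_{dd_1}(p)=1$. By Dirichlet's theorem, $dd_1$ or $dd_1D$ is a square. That is, $d_1\in\{d,d'\}$. So each character of $\Cl(D)$ occurs at most twice in the sum defining $\xi$, and orthogonality gives
\[
\sum_{Q\in\Cl(D)}\abs{\xi(Q)}^2\leq\frac{2h(D)}{\sqrt D}\sum_{\substack{d,d'\in\D\\dd'=D}}\frac1{dd'} .
\]
Now Lemma \ref{lem:cycles}, formula \eqref{eq:class-number} and Lemma \ref{lem:class} show that
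\[
\sum_{f\in\B_k}w_f\abs{E(f)}^2\ll k\Big(\sum_{d\neq d'}\frac{L(1,\chi_{dd'})}{dd'}+1\Big)\ll k(\log k)^2 .
\]

\smallskip
\textit{Step 2: equal discriminants.} For $d\in\D$ the twist $F_f\times\chi_d$ has level $d^2$ and root number $+1$. Splitting its Mellin integral at $y=1/\abs d$ gives
\[
L(\half,F_f\times\chi_d)=2\sum_{n\geq1}\frac{\lambda_f(n)\chi_d(n)}{\sqrt n}V_k\Big(\frac{2\pi n}{\abs d}\Big).
\]
By \eqref{eq:KZ} we therefore have
\begin{equation}\label{eq:A}
w_f^{1/2}A(f)=\frac13\sum_{n\geq1}\frac{\lambda_f(n)}{w_f^{1/2}}\,\frac{b(n)}{\sqrt n},\qquad b(n)=\sum_{d\in\D}\frac{\chi_d(n)}{\abs d}V_k\Big(\frac{2\pi n}{\abs d}\Big).
\end{equation}
We must show that this function of $f$ has norm $O(\sqrt k\log k)$ in $\ell^2(\B_k)$.

For $n\leq k/40$ the cut-off is $1+O(2^{-k})$ by \eqref{eq:V}. Moreover, for $d\neq d'$,
\[
\sum_{n\leq k/40}\frac{\chi_{dd'}(n)}n=L(1,\chi_{dd'})+O(X^2/k).
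\]
Opening the square and using Lemma \ref{lem:class}, we find
\[
\sum_{n\leq k/40}\frac{b(n)^2}n\ll\log k+\sum_{d\neq d'}\frac{L(1,\chi_{dd'})+1}{dd'}\ll(\log k)^2 .
\]
By Lemma \ref{lem:sieve}, this part of \eqref{eq:A} has norm $O(\sqrt k\log k)$.

Split the rest into dyadic blocks $R<n\leq2R$ and $Y<\abs d\leq2Y$, with $R\geq k/40$ and $\frac12\leq Y\leq X$. Let $b_Y(n)$ be the corresponding part of $b(n)$. For $d\neq d'$ in the block, the partial sums of $\chi_{dd'}$ are $O(Y^2)$. Since $V_k$ is positive and decreasing, partial summation gives
\[
\sum_{R<n\leq2R}b_Y(n)^2\ll\Big(\frac RY+Y^2\Big)V_k\Big(\frac{\pi R}Y\Big)^2\ll\frac RY\Big(1+\frac R{kY}\Big)^{-4}.
\]
Here we used $Y^3\leq R$ and \eqref{eq:V}. By Lemma \ref{lem:sieve} the block has norm
\[
\ll\Big(\frac RY\Big)^{1/2}\Big(1+\frac R{kY}\Big)^{-2}.
\]
The sum of this over dyadic $R$ is $O(\sqrt k)$, and there are $O(\log k)$ values of $Y$. The proof is complete.
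\end{proof}

We can now treat any linear form which has the shape of an approximate functional equation and carries enough of its mass on $\D$.

\begin{theorem}\label{thm:linear}
There is an absolute constant $c_0>0$ with the following property. Let $\delta>0$, let $k$ be sufficiently large in terms of $\delta$, and let $\beta_n\in\C$ satisfy
\begin{equation}\label{eq:hyp}
\abs{\beta_n}\leq n^{-1/2}(1+n/k)^{-2}\quad(n\geq1),\qquad\sum_{d\in\D}\abs{\beta_{\abs d}}^2\geq\delta\log k .
\end{equation}
Put $\Lc(f)=\sum_{n\geq1}\beta_na_f(n)$. Then
\begin{equation}\label{eq:second}
\sum_{f\in\B_k}\abs{\Lc(f)}^2\ll k\log k,
\end{equation}
and at least $c_0\delta^8k$ forms $f\in\B_k$ satisfy $\abs{\Lc(f)}\geq c_0\delta\sqrt{\log k}$.
\end{theorem}

\begin{proof}
By Lemma \ref{lem:sieve}, the terms $n\leq k$ of $\Lc$ have norm $O(\sqrt{k\log k})$ in $\ell^2(\B_k)$. For $R\geq k$, the terms $R<n\leq2R$ have norm $O(\sqrt R\,(k/R)^2)$. This proves \eqref{eq:second}, and it shows that the terms $n>k^{3/2}$ have norm $O(1)$.

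Let
\[
M(f)=\sum_{d\in\D}\beta_{\abs d}\,a_f(\abs d).
\]
By the same lemma, $M$ has norm $O(\sqrt{k\log k})$. We apply \eqref{eq:petersson} to the terms $n\leq k^{3/2}$ of $\Lc$, and the Cauchy--Schwarz inequality to the others. This gives
\[
\sum_{f\in\B_k}\Lc(f)\overline{M(f)}=\frac{2k-1}3\sum_{d\in\D}\abs{\beta_{\abs d}}^2+O(\sqrt{k\log k}),
\]
whence
\begin{equation}\label{eq:mixed}
\sum_{f\in\B_k}\abs{\Lc(f)M(f)}\geq\half\delta k\log k .
\end{equation}

Let $\mathcal S$ be the set of $f\in\B_k$ with $\abs{\Lc(f)}\geq c_0\delta\sqrt{\log k}$. The forms outside $\mathcal S$ contribute to \eqref{eq:mixed} at most
\[
c_0\delta\sqrt{\log k}\sum_{f\in\B_k}\abs{M(f)}\ll c_0\delta k\log k .
\]
If $c_0$ is small enough, this is at most $\frac14\delta k\log k$. H\"older's inequality, together with \eqref{eq:second}, Proposition \ref{prop:fourth} and \eqref{eq:lau-wu}, then yields
\begin{align*}
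\tfrac14\delta k\log k&\leq\sum_{f\in\mathcal S}\abs{\Lc(f)M(f)}\\
&\leq\Big(\sum_f\abs{\Lc(f)}^2\Big)^{\frac12}\Big(\sum_fw_f\abs{M(f)}^4\Big)^{\frac14}\Big(\sum_fw_f^{-2}\Big)^{\frac18}(\#\mathcal S)^{\frac18}\\
&\ll k^{\frac78}(\log k)(\#\mathcal S)^{\frac18}.
\end{align*}
Thus $\#\mathcal S\gg\delta^8k$, with an implied constant independent of $c_0$. Decreasing $c_0$ if necessary gives the theorem.
\end{proof}

\section{The formulation for $L$-values}\label{sec:L}

For a periodic function $\chi\colon\Z\to\C$ put
\[
L(s,f\times\chi)=\sum_{n\geq1}a_f(n)\chi(n)n^{-s}.
\]
When $\chi(n)=e(un/q)$ we write $L(s,f,u/q)$. The integral
\begin{equation}\label{eq:mellin}
\int_0^\infty f\Big(\frac uq+iy\Big)y^{s+\frac{\kappa-1}2}\frac{dy}y=(2\pi)^{-s-\frac{\kappa-1}2}\,\Gamma\Big(s+\frac{\kappa-1}2\Big)L(s,f,u/q)
\end{equation}
continues these additive twists to entire functions. Every $L(s,f\times\chi)$ is a finite linear combination of them.

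\subsection{Vorono\"i summation at cusps of odd denominator}

The next lemma is a Mellin form of the Vorono\"i formula of \cite{duke-iwaniec,assing-corbett}. What we need from the plus space is that the dual sum is supported on multiples of $4$, and so avoids $\D$. We include the short derivation.

\begin{lemma}\label{lem:voronoi}
Let $q\geq1$ be odd, $\gcd(u,q)=1$ and $4uv\equiv-1\pmod q$. Let $t\in\R$ and $s_0=\frac\kappa2+it$. There is a complex number $\eta$ of modulus $1$, independent of $f\in\B_k$, such that
\begin{multline*}
L(\half+it,f,u/q)=\sum_{n\geq1}\frac{a_f(n)}{n^{1/2+it}}\,e\Big(\frac{un}q\Big)V_{s_0}\Big(\frac{\pi n}{2q}\Big)\\
+\eta\sqrt2\sum_{4\mid n}\frac{a_f(n)}{n^{1/2-it}}\,e\Big(\frac{vn}{4q}\Big)V_{\overline{s_0}}\Big(\frac{\pi n}{2q}\Big).
\end{multline*}
\end{lemma}

\begin{proof}
Choose $\gamma=\left(\begin{smallmatrix}*&u\\4v&q\end{smallmatrix}\right)\in\Gamma_0(4)$. For $y>0$ put $z=\frac v{4q}+iy$ and $z'=-1/(16z)$. A direct computation gives
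\[
\gamma z'=\frac uq+\frac i{16q^2y},\qquad(4vz'+q)(-4iz)=4qy .
\]
Modularity under $\gamma$, followed by \eqref{eq:fricke}, therefore shows that
\[
f\Big(\frac uq+\frac i{16q^2y}\Big)=\eta_0\sqrt2\,(4qy)^\kappa f_0\Big(\frac v{4q}+iy\Big).
\]
Here $\eta_0$ is a root of unity which is independent of $f$ and, by continuity, of $y$. Split \eqref{eq:mellin} at $y=1/(4q)$. In the lower range substitute $y\mapsto1/(16q^2y)$ and use the last identity. Integrating both Fourier series term by term gives the lemma, with
\[
\eta=\eta_0\Big(\frac\pi{2q}\Big)^{2it}\frac{\Gamma(\overline{s_0})}{\Gamma(s_0)} .\qedhere
\]
\end{proof}

\subsection{Non-vanishing on the critical line}

\begin{theorem}\label{thm:L}
Let $q\geq1$ be odd, and let $\chi\colon\Z/q\Z\to\C$ be a function which is not identically zero on $(\Z/q\Z)^\times$. There are $c>0$ and $k_0$, depending only on $\chi$, such that for every integer $k\geq k_0$ and every real $t$ with $\abs t\leq\sqrt k$, at least $c\,\#\B_k$ of the forms $f\in\B_k$ satisfy
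\[
c\sqrt{\log k}\ \leq\ \abs{L(\half+it,f\times\chi)}\ \leq\ c^{-1}\sqrt{\log k}.
\]
In particular, $L(\frac12,f)\neq0$ for a positive proportion of $f\in\B_k$.
\end{theorem}

\begin{proof}
In this proof the implied constants may depend on $\chi$. Write $\chi$ as a linear combination of additive characters, whose reduced denominators divide $q$, and apply Lemma \ref{lem:voronoi} to each. This gives
\[
L(\half+it,f\times\chi)=\sum_{n\geq1}\beta_na_f(n)
\]
with $\beta_n$ independent of $f$. By \eqref{eq:V} we have $\beta_n\ll n^{-1/2}(1+n/k)^{-2}$. For odd $n\leq X$ the dual sums are absent, and \eqref{eq:V} gives
\[
\beta_n=n^{-1/2-it}\big(\chi(n)+O(2^{-k/2})\big).
\]
Choose $m$ coprime to $q$ with $\chi(m)\neq0$. As $q$ is odd, the square-free integers $n$ with $n\equiv m\pmod q$ and $n\equiv(-1)^k\pmod4$ have positive density. Hence
\[
\sum_{d\in\D}\abs{\beta_{\abs d}}^2\gg\log k .
\]
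So a constant multiple of $(\beta_n)$ satisfies \eqref{eq:hyp} with some $\delta\gg1$.

Theorem \ref{thm:linear} now provides $\gg k$ forms with $\abs{L(\half+it,f\times\chi)}\gg\sqrt{\log k}$. It also gives
\begin{equation}\label{eq:L-second}
\sum_{f\in\B_k}\abs{L(\half+it,f\times\chi)}^2\ll k\log k .
\end{equation}
Thus only $O(c^2k)$ forms violate the upper bound in the theorem, and we conclude by taking $c$ small.
\end{proof}

\begin{rem}
Some condition on the period is necessary. Integrating \eqref{eq:fricke} along the imaginary axis shows that $L(\frac12,f\times\chi)=0$ for every $f\in\B_k$ when $\chi(n)=1-\epsilon_k\sqrt2\,\delta_{4\mid n}$.
\end{rem}

\begin{cor}\label{cor:moments}
Under the hypotheses of Theorem \ref{thm:L}, uniformly for $0<r\leq2$,
\[
\frac1{\#\B_k}\sum_{f\in\B_k}\abs{L(\half+it,f\times\chi)}^r\asymp_\chi(\log k)^{r/2}.
\]
\end{cor}

\begin{proof}
The lower bound is immediate from Theorem \ref{thm:L}. The upper bound follows from \eqref{eq:L-second} and H\"older's inequality.
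\end{proof}

\end{document}
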